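\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem*{Cor}{Corollary}
\newtheorem*{Setting}{Setting}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\cat}{\mathrm{CAT}(0)}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\midp}{\mathrm{mid}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title[Linear escape with heavy tails]{Linear escape of random walks with heavy tails on $\cat$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

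\begin{abstract}
Let a countable group $\Gamma$ act isometrically on a complete $\cat$ space $Y$, with no fixed point in $\partial Y$ and no invariant flat subspace. We show that if $Y$ has finite telescopic dimension, then every nondegenerate random walk on $\Gamma$ almost surely escapes at least linearly in $Y$, with a stretched exponential bound on the probability of slow escape. Neither symmetry nor any moment condition is assumed. If $Y$ is proper, the same holds for walks with finite logarithmic moment. We construct proper $\cat$ cube complexes showing that the logarithm cannot be replaced by any function of slower growth. This determines the optimal moment assumption in both cases of a theorem of Izeki, which treats symmetric walks with finite second moment.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a countable group and $\mu$ a probability measure on it. The position at time $n$ of the associated random walk is the product $Z_n=g_1\cdots g_n$ of independent elements with law $\mu$. Its law is the convolution power $\mu^n$. We call $\mu$ {\it nondegenerate} if its support generates $\Gamma$ as a semigroup. For symmetric $\mu$ this is the same as generating $\Gamma$ as a group.

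Suppose that $\Gamma$ acts on a complete $\cat$ space $Y=(Y,d)$ through a homomorphism $\rho\colon\Gamma\to\Isom(Y)$. We write $gy$ for $\rho(g)y$, fix $o\in Y$, and put $|g|=d(o,go)$. When $\int|g|\,d\mu<\infty$, the ratio $|Z_n|/n$ converges almost surely to a constant $l_\rho(\Gamma,\mu)$, the {\it rate of escape}. A.~Karlsson and G.~Margulis \cite{KM} proved that $Z_no$ converges to a point of $\partial Y$ if this constant is positive. Criteria for positivity go back to H.~Furstenberg \cite{Fu} in the case of linear groups. They were obtained by J.~Maher and G.~Tiozzo \cite{MT} for Gromov hyperbolic spaces, by T.~Fern\'os, J.~L\'ecureux and F.~Math\'eus \cite{FLM} for finite-dimensional cube complexes, and by C.~Le Bars \cite{LB} for actions with rank one isometries.

A criterion requiring no such structure is due to H.~Izeki \cite[Theorem A]{Iz}. Assume that $Y$ is proper or of finite telescopic dimension, that $\Gamma$ fixes no point of $\partial Y$, and that $\mu$ is symmetric and nondegenerate with $\int|g|^2d\mu<\infty$. His theorem says that $l_\rho(\Gamma,\mu)=0$ forces $\Gamma$ to preserve a {\it flat subspace}, that is, a convex subset isometric to $\R^k$ for some $k\ge0$. This refines part of a theorem of U.~Bader, B.~Duchesne and J.~L\'ecureux \cite{BDL} on boundary maps. It is also a main ingredient of the fixed-point theorems for torsion groups in \cite{IK} and \cite{HIJKW}. The proof minimizes an energy, and so depends on the second moment.

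In negative curvature, on the other hand, no moment is needed. S.~Gou\"ezel \cite{Go} proved linear escape with exponential bounds for all nonelementary walks on hyperbolic spaces, and I.~Choi \cite{Cho} extended his method to actions with contracting isometries. It is thus natural to ask whether Izeki's theorem holds for every nondegenerate $\mu$. Without a first moment we have $\limsup|Z_n|/n=\infty$ by the Borel--Cantelli lemma, so the question concerns $\liminf|Z_n|/n$. The difficulty is that rare long jumps might cancel the progress made between them. We show that the answer is different in the two cases of Izeki's theorem.

\begin{Main}\label{A}
Let a countable group $\Gamma$ act isometrically on a complete $\cat$ space $Y$ without fixing a point of $\partial Y$, and let $\mu$ be a nondegenerate probability measure on $\Gamma$. Suppose that either
\begin{enumerate}
\item[(i)] $Y$ has finite telescopic dimension, or
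\item[(ii)] $Y$ is proper and $\int\log(1+|g|)\,d\mu(g)<\infty$.
\end{enumerate}
If $\Gamma$ preserves no flat subspace, then there are $\kappa,\beta>0$ such that
\begin{equation}\label{eq:main}
\sup_{x,y\in Y}\PP\big(d(x,Z_ny)\le\kappa n\big)\le\exp(-n^\beta)
\end{equation}
for all large $n$. The exponent $\beta$ depends only on the action. In particular, if $\liminf_n|Z_n|/n=0$ with positive probability, then $\Gamma$ preserves a flat subspace.
\end{Main}

Recall that $Y$ has {\it finite telescopic dimension} if the geometric dimensions of its asymptotic cones are bounded. This class contains all finite-dimensional $\cat$ spaces and all proper cocompact ones \cite{CL}. The next theorem shows that the logarithm in (ii) is optimal, and that in case (ii) the bound \eqref{eq:main} cannot be made exponential.

\begin{Main}\label{B}
Let $\phi\colon[0,\infty)\to[0,\infty)$ be nondecreasing with $\phi(t)/\log t\to0$ as $t\to\infty$, and let $\Gamma$ be the free product of countably infinitely many groups of order two. There is a proper action of $\Gamma$ on a proper $\cat$ cube complex $Y$, with no fixed point in $\partial Y$ and no invariant flat subspace, for which the following hold.

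$(1)$ There is a symmetric nondegenerate $\mu$ with $\int\phi(|g|)\,d\mu<\infty$ such that $|Z_{n_k}|/n_k\to0$ almost surely along a deterministic sequence $n_k\to\infty$.

$(2)$ There is a symmetric nondegenerate $\mu'$ with $\int\log(1+|g|)\,d\mu'<\infty$ whose walk satisfies $\frac1n\log\PP(|Z_n|\le\kappa n)\to0$ for every $\kappa>0$.
\end{Main}

We do not know whether \eqref{eq:main} can be made exponential in case (i), nor whether Theorem~\ref{B} holds for some finitely generated group.

The proof of Theorem~\ref{A} uses no harmonic maps and does not rely on \cite{Iz}. It runs as follows. After passing to a minimal invariant subset and removing its Euclidean factor, no limit of distance functions is affine. This step, and the averaging of distance functions that follows it, come from the work of S.~Adams and W.~Ballmann \cite{AB} and of P.-E.~Caprace and A.~Lytchak \cite{CL} on amenable groups. We deduce that the {\it expected} distance from any point grows linearly, at a rate which is uniform over all truncations of $\mu$. Only here do (i) and (ii) play different roles.

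With heavy tails, a bound on expectations says little about typical paths. To go further we write each increment as the product of a finitely supported element and an arbitrary one, as Gou\"ezel does with Schottky sets in \cite{Go}. In place of his pivotal times we use the convexity of balls: if two independent continuations of the walk end in a ball, then their midpoint lies in it too. Together with the Schwarz inequality, this shows that a long stretch of moderate increments protects almost all the distance gained so far against everything that happens later. It then remains to add up the gains made between such stretches.

When the first moment is finite, Theorem~\ref{A} and \cite{KM} give convergence to $\partial Y$ unless there is an invariant flat subspace. Also, a group with Kazhdan's property $(T)$ fixes a point in any flat subspace that it preserves. Hence we have the following.

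\begin{Cor}
Let a countable group with property $(T)$ act isometrically on a complete $\cat$ space $Y$ of finite telescopic dimension, fixing no point of $Y\cup\partial Y$. Then $\liminf_n|Z_n|/n>0$ almost surely for every nondegenerate random walk.
\end{Cor}

The reduction to a minimal action is made in \S\ref{sec:min}, and the expected distance is estimated in \S\ref{sec:mean}. In \S\ref{sec:conv} we prove the probability estimates that come from convexity. Theorems~\ref{A} and \ref{B} are proved in \S\ref{sec:A} and \S\ref{sec:B}. The proof of Theorem~\ref{A} begins by changing the measure $\mu$, and \S\ref{sec:change} justifies this change.

\section{Minimal actions on $\cat$ spaces}\label{sec:min}

All $\cat$ spaces are complete, and our general reference is \cite{BH}. We write $|y|=d(o,y)$ for $y\in Y$, and $\midp(p,q)$ for the midpoint of $[p,q]$. We use the midpoint inequality and Reshetnyak's quadruple inequality (see \cite[\S2]{St}):
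\begin{gather}
d(x,\midp(p,q))^2\le\tfrac12d(x,p)^2+\tfrac12d(x,q)^2-\tfrac14d(p,q)^2,\label{eq:mid}\\
d(x,q)^2-d(x,p)^2+d(x',p)^2-d(x',q)^2\le2d(p,q)\,d(x,x').\label{eq:quad}
\end{gather}
If a bounded set $B$ has circumcenter $c$ and circumradius $\rad(B)$, then the strong convexity of squared distances gives
\begin{equation}\label{eq:circ}
\sup_{p\in B}d(q,p)^2\ge\rad(B)^2+d(q,c)^2\qquad(q\in Y).
\end{equation}

An action is {\it minimal} if $Y$ is the only nonempty invariant closed convex subset. In that case every invariant continuous convex function is constant. Let $\HH=\HH(Y)$ be the closure of $\{d(x,\cdot)-|x|\mid x\in Y\}$ in the topology of pointwise convergence. It is a compact set of $1$-Lipschitz convex functions, and is metrizable if $Y$ is separable. If $Y$ is proper, it consists of the normalized distance functions and the Busemann functions $b_\xi$, $\xi\in\partial Y$. A function is {\it affine} if it is affine along every geodesic; constants count as affine.

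\begin{Theorem}[Caprace--Lytchak]\label{CL}
Let $Y$ have finite telescopic dimension.

$(1)$ There is $\delta\in(0,1/2)$ such that, for all large $r$, every $B\subset Y$ with $\diam(B)\le(\sqrt2+\delta)r$ satisfies $\rad(B)\le(1-2\delta)r$.

$(2)$ If a group of isometries permutes a nested family of nonempty closed convex sets with empty intersection, then it fixes a point of $\partial Y$.

$(3)$ If $Y$ is not a point, $\Isom(Y)$ acts minimally, and $\HH$ contains an affine function, then $Y$ splits as $\R\times Y'$.
\end{Theorem}

Here (1) follows from \cite[Theorem 1.3]{CL}, and (3) is \cite[Proposition 4.8]{CL}. Assertion (2) combines \cite[Theorem 1.1, Proposition 2.1]{CL} with \cite[Proposition 1.4]{BL}.

We need the counterpart of (3) for proper spaces. It belongs to the theory of flat points in \cite{AB}, and we include a proof. A {\it Clifford translation} is an isometry with constant displacement.

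\begin{Lemma}\label{flat}
Let $Y$ be proper and not a point, and let $\Isom(Y)$ act minimally. If $\HH$ contains an affine function, then $Y$ has a nontrivial Clifford translation.
\end{Lemma}

\begin{proof}
If $d(x,\cdot)$ is affine, then by \eqref{eq:mid} it embeds $Y$ isometrically in $[0,\infty)$. Then $\Isom(Y)$ has a fixed point, which is impossible. Hence $\Xi=\{\xi\in\partial Y\mid b_\xi\text{ is affine}\}$ is nonempty.

Let $\xi\in\Xi$ and $p\ne q$. Let $c$ be the ray from $p$ to $\xi$, and put $f_\xi(p)=c(1)$. The convex function $t\mapsto d(q,c(t))^2-t^2$ has slope $-2d(p,q)\cos\angle_p(q,\xi)$ at $0$ and slope $2(b_\xi(q)-b_\xi(p))$ at infinity. Differentiate $b_\xi-b_\xi(p)\le d(\cdot,c(1))-1$ along $[p,q]$ at $p$. Since $b_\xi$ is affine, this shows that the second slope is at most the first. Thus the function is affine, and
\begin{equation}\label{eq:flat}
d(q,f_\xi(p))^2=d(q,p)^2+1+2\big(b_\xi(q)-b_\xi(p)\big).
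\end{equation}
Applying this twice shows that $f_\xi$ is an isometric embedding.

For $\xi,\eta\in\Xi$, the number $a(\xi,\eta)=b_\xi(f_\eta(p))-b_\xi(p)$ does not depend on $p$, because an affine Lipschitz function has the same slope on asymptotic rays. By \eqref{eq:flat}, $d(f_\eta(p),f_\xi(p))^2=2+2a(\xi,\eta)$. So this distance is independent of $p$, and $a$ is symmetric. Expanding $d(q,f_\xi f_\eta(p))^2$ by \eqref{eq:flat} now gives an expression symmetric in $\xi$ and $\eta$. Hence $f_\xi$ and $f_\eta$ commute.

The function $u(p)=\sup_{\xi\in\Xi}d(p,f_\xi(Y))$ is continuous, convex and invariant, hence constant. Given $\varepsilon>0$, choose $\xi_1,\dots,\xi_k\in\Xi$ such that the points $f_{\xi_i}(o)$ are $\varepsilon$-dense in $\{f_\xi(o)\mid\xi\in\Xi\}$. The point $f_{\xi_1}\cdots f_{\xi_k}(o)$ lies in every $f_{\xi_i}(Y)$, so $u\le\varepsilon$ there. Therefore $u=0$, and each $f_\xi$ is a surjective isometry with displacement $1$.
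\end{proof}

\begin{Proposition}\label{reduce}
In proving Theorem~\ref{A}, we may assume the following.
\begin{enumerate}
\item[(a)] The action is minimal, has unbounded orbits, and fixes no point of $\partial Y$.
\item[(b)] No function in $\HH$ is affine.
\item[(c)] There are a finite symmetric set $S\subset\Gamma$ containing $e$ and $c_0\in(0,1]$ such that $\max_{s\in S}d(y,sy)\ge c_0|y|-1/c_0$ for all $y\in Y$.
\end{enumerate}
\end{Proposition}

\begin{proof}
A nested family of nonempty invariant closed convex sets has nonempty intersection. In case (i) this is Theorem~\ref{CL} (2). In case (ii), the projections of $o$ to these sets would otherwise be unbounded. Since $g$ moves each of them by at most $|g|$, they would accumulate at a fixed point of $\partial Y$. So there is a minimal invariant closed convex subset $Y_0$.

By \cite[II.6.15]{BH}, $Y_0=H\times Y'$, where $H$ is a Hilbert space, $Y'$ has no nontrivial Clifford translation, and the action splits. Our assumptions make $H$ finite-dimensional. As there is no invariant flat subspace, $Y'$ is not a point, and so the action on $Y'$ satisfies (a). The projection $Y\to Y_0\to Y'$ is equivariant and $1$-Lipschitz. Hence (i) or (ii) passes to $Y'$, and \eqref{eq:main} for $Y'$ implies it for $Y$. We replace $Y$ by $Y'$. Then (b) follows from Theorem~\ref{CL} (3) or Lemma~\ref{flat}. Note that $Y$ is now separable, being the closed convex hull of an orbit.

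If (c) fails, there are $y_n$ with $|y_n|\to\infty$ and $d(y_n,gy_n)/|y_n|\to0$ for every $g$. In case (ii), any accumulation point of $\{y_n\}$ in $\partial Y$ is fixed, a contradiction. In case (i), we may assume that $d(y_n,\cdot)-|y_n|\to h\in\HH$. Apply \eqref{eq:quad} with $x=y_n$ and $x'=g^{-1}y_n$, and divide by $2|y_n|$. In the limit, $h(q)-h(p)\le h(gq)-h(gp)$ for all $p,q$, so $h\circ g-h$ is constant. Thus $\Gamma$ permutes the nonempty sublevel sets of $h$. Their intersection is invariant and differs from $Y$ by (b), so it is empty. This contradicts Theorem~\ref{CL} (2).
\end{proof}

\section{Growth of the expected distance}\label{sec:mean}

\begin{Setting}
In \S\S\ref{sec:mean}--\ref{sec:A} and \S\ref{sec:change}, $Y$ is proper or of finite telescopic dimension, and {\rm(a)--(c)} hold. We take $o$ to be the barycenter of a probability measure $\omega$ on $Y$ with full support and finite second moment.
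\end{Setting}

Such an $\omega$ exists since $Y$ is separable. The change of basepoint affects only the value of $c_0$.

\begin{Lemma}\label{gain}
For every $R>0$ there is a finitely supported probability measure $\nu_R$ on $\Gamma$ such that $\int d(x,gy)\,d\nu_R(g)\ge|x|+1$ whenever $x\in Y$ and $|y|\le R$.
\end{Lemma}

\begin{proof}
We claim that some convex combination of the functions $h\mapsto h(go)$, $g\in\Gamma$, is strictly positive on $\HH$. If not, the Hahn--Banach theorem gives a probability measure $\lambda$ on $\HH$ such that the convex function $F=\int h\,d\lambda(h)$ is nonpositive on $\Gamma o$. By minimality $F\le0$ on $Y$. Jensen's inequality \cite[\S6]{St} gives $0=F(o)\le\int F\,d\omega$, so $F=0$. Then the nonnegative quantity $h(p)+h(q)-2h(\midp(p,q))$ has integral zero for all $p,q$. Hence every $h$ in the support of $\lambda$ is affine, contrary to (b).

By compactness of $\HH$, we obtain a finitely supported $\nu$ and $a>0$ with $\int d(x,go)\,d\nu\ge|x|+a$ for all $x$. By induction, $\int d(x,go)\,d\nu^j\ge|x|+ja$. Take $\nu_R=\nu^j$ with $ja\ge R+1$.
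\end{proof}

The next lemma is the reason why no moment is needed in case (i).

\begin{Lemma}\label{hull}
If $Y$ has finite telescopic dimension, there are a finite set $S'\subset\Gamma$ and $r>0$ such that, for every $y\in Y$, the convex hull of $S'y$ contains a point $z$ with $|z|<r$.
\end{Lemma}

\begin{proof}
Take $\delta$ from Theorem~\ref{CL} (1), and put $j=\lceil(4/(c_0\delta))^2\rceil$ and $M=\lceil\delta^{-2}\rceil+1$. Below, $r$ is large and independent of $y$. We first show that
\begin{equation}\label{eq:rad}
\rad(S^jq)\ge(1-\delta)r\qquad\text{if }|q|=r.
\end{equation}
Suppose not. For $i\le j$, the circumcenter $u_i$ of $S^iq$ then satisfies $|u_i|>\delta r$. By (c), $d(u_i,su_i)\ge c_0\delta r/2$ for some $s\in S$. The set $S^{i+1}q$ contains both $S^iq$ and $sS^iq$, so \eqref{eq:circ} gives $\rad(S^{i+1}q)^2\ge\rad(S^iq)^2+(c_0\delta r/4)^2$. Hence $\rad(S^jq)\ge r$, a contradiction.

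For $1\le i\le M$, let $C_i$ be the closed convex hull of $S^{2ij}y$, and $z_i$ its point nearest to $o$. It suffices to prove $|z_M|<r$. Suppose the contrary. Then $|z_i|\ge r$ for all $i$, and we take $q_i\in[o,z_i]$ with $|q_i|=r$.

Let $i<i'$ and $g\in S^{2j}$. Since $gz_i\in C_{i'}$, we have $|gz_i|^2\ge|z_{i'}|^2+d(gz_i,z_{i'})^2$. So the comparison angle at $o$ between $gz_i$ and $z_{i'}$ is at most $\pi/2$, and the point $q\in[o,gz_i]$ with $|q|=r$ satisfies $d(q,q_{i'})\le\sqrt2r$. Comparing the geodesics $[o,gz_i]$ and $[go,gz_i]$ gives $d(q,gq_i)\le2|g|$. Consequently, for large $r$, points of two different sets $B_i=S^jq_i$ are at distance at most $(\sqrt2+\delta)r$.

Choose $p_1\in B_1$. By \eqref{eq:rad}, we can successively choose $p_{i+1}\in B_{i+1}$ at distance at least $(1-\delta)r$ from the circumcenter of $\{p_1,\dots,p_i\}$. Each set $\{p_1,\dots,p_i\}$ has radius at most $(1-2\delta)r$ by Theorem~\ref{CL} (1). Thus consecutive circumcenters are at least $\delta r$ apart. By \eqref{eq:circ}, the squared radius grows by at least $\delta^2r^2$ at each step. It therefore reaches $r^2$, a contradiction.
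\end{proof}

\begin{Lemma}\label{star}
There are a finite set $S_0\subset\Gamma$, $\theta\in(0,1)$ and $R>0$ with the following property. For each $y\in Y$ there are a probability measure $\pi_y$ on $S_0$ and a point $y^*$ with $|y^*|\le\theta|y|$ such that
\begin{equation}\label{eq:star}
\int d(x,sy)\,d\pi_y(s)\ge d(x,y^*)+\mathbf 1_{\{|y|\le R\}}\qquad\text{for all }x\in Y.
\end{equation}
If $Y$ has finite telescopic dimension, then also $|y^*|\le R$.
\end{Lemma}

\begin{proof}
For $|y|\le R$, take $\pi_y=\nu_R$ and $y^*=o$. It remains to choose $R$ and treat $|y|>R$.

If $Y$ has finite telescopic dimension, take $R=2r$, $\theta=1/2$ and $y^*=z$ as in Lemma~\ref{hull}. The point $z$ is obtained from $S'y$ by finitely many geodesic interpolations. Multiplying the interpolation weights gives $\pi_y$, and \eqref{eq:star} follows from convexity.

Otherwise choose $s\in S$ with $d(y,sy)\ge c_0|y|-1/c_0$, and put $y^*=\midp(y,sy)$ and $\pi_y=(\delta_e+\delta_s)/2$. By \eqref{eq:mid}, $|y^*|^2\le(1-c_0^2/8)|y|^2$ when $R$ is large.
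\end{proof}

\begin{Proposition}\label{mean}
Let $\alpha\in(0,1/2]$ and let $W$ be a nonnegative random variable. Suppose that $Y$ has finite telescopic dimension or that $\E\log(1+W)<\infty$. Then there are $\kappa\in(0,1]$ and $C>0$ with the following property. Let $\nu$ be a probability measure on $\Gamma$ with finite first moment, such that $\nu(s)\ge\alpha$ for $s\in S_0$ and $\nu(|g|>t)\le\PP(W>t)$ for all $t$. Then
\[
\int d(x,go)\,d\nu^m(g)\ge|x|+\kappa m-C\int|g|\,d\nu(g)\qquad(x\in Y,\ m\ge1).
\]
\end{Proposition}

\begin{proof}
For each $y$ write $\nu=\alpha\pi_y+(1-\alpha)\lambda_y$, where $\lambda_y\le2\nu$ is a probability measure. Define a Markov chain on $Y$ starting at $y_0=o$. From $y$ it moves to $y^*$ with probability $\alpha$, and otherwise it moves to $gy$, where $g$ has law $\lambda_y$.

The function $F_m(y)=\int d(x,gy)\,d\nu^m(g)$ is an average of distance functions. By \eqref{eq:star},
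\[
F_m(y)=\int F_{m-1}(gy)\,d\nu(g)\ge\E\big(F_{m-1}(y_{i+1})\mid y_i=y\big)+\alpha\mathbf 1_{\{|y|\le R\}}.
\]
Iterating, we get
\[
F_m(o)\ge|x|-\E|y_m|+\alpha\sum_{i<m}\PP(|y_i|\le R).
\]
Since $\E|y_{i+1}|\le(1-\alpha(1-\theta))\E|y_i|+\int|g|\,d\nu$, we have $\E|y_m|\le C\int|g|\,d\nu$ with $C=1/(\alpha(1-\theta))$. It remains to bound $\PP(|y_i|\le R)$ from below, uniformly in $i$ and $\nu$.

If $Y$ has finite telescopic dimension, this probability is at least $\alpha$. In the other case, we can couple the chain with independent identically distributed pairs $(\theta_i,W_i)$ so that $|y_i|\le\theta_i|y_{i-1}|+W_i$. Here $(\theta_i,W_i)=(\theta,0)$ with probability $\alpha$; otherwise $\theta_i=1$ and $W_i$ has tail $\min\{1,2\PP(W>t)\}$. Reversing the order of the pairs shows that every $|y_i|$ is stochastically dominated by
\[
\sum_{j\ge1}\theta_1\cdots\theta_{j-1}W_j .
\]
This series converges almost surely. Indeed, the products decay exponentially, while the logarithmic moment gives $\log(1+W_j)/j\to0$. So there is $M$, depending only on $\alpha$, $\theta$ and $W$, with $\PP(|y_i|\le M)\ge1/2$ for all $i$. Choose $j$ with $\theta^jM\le R$. By considering the event that the last $\min\{i,j\}$ moves are of the form $y\mapsto y^*$, we obtain $\PP(|y_i|\le R)\ge\alpha^j/2$.
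\end{proof}

\begin{Corollary}\label{sigma}
There is a symmetric finitely supported probability measure $\sigma$ on $\Gamma$ such that
\[
\sigma\{s\mid d(x,so)<|x|+1\}\le e^{-60}\qquad\text{for all }x\in Y.
\]
\end{Corollary}

\begin{proof}
Let $\nu$ be uniform on $S_0\cup S_0^{-1}$. Proposition~\ref{mean} gives $m$ such that, for the $\nu$-walk and every $x$, the sequence $d(x,Z_{jm}o)-j$ is a submartingale. Its increments are bounded independently of $x$. By Azuma's inequality, $\sigma=\nu^{jm}$ works for large $j$.
\end{proof}

We fix this $\sigma$, and $L\ge1$ with $|s|\le L$ on its support. Both depend only on the action.

\section{Some consequences of the convexity of balls}\label{sec:conv}

In this section the increments are $g_i=s_iw_i$, where all the $s_i$ and $w_i$ are independent, $s_i$ has law $\sigma$, and $w_i$ has an arbitrary law $\tau$. No constant will depend on $\tau$. We study the concentration function and the median exit time,
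\[
Q_n(r)=\sup_{x,y\in Y}\PP\big(d(x,Z_ny)\le r\big),\qquad
t(r)=\inf\Big\{j\ \Big|\ \PP\big(\max_{i<j}|Z_i|>r\big)\ge\tfrac12\Big\}.
\]
Clearly $Q_n(r)$ is nonincreasing in $n$, and $t(r)$ is nondecreasing in $r$.

Fix $x,y\in Y$ and $n$. For $1\le i\le n$, put $p=Z_{i-1}o$ and $q=Z_{i-1}s_io$. We call $i$ {\it good} if
\[
d(x,q)\ge d(x,p)+1\quad\text{and}\quad d(Z_ny,p)\ge d(Z_ny,q)+1,
\]
and {\it bad} otherwise.

\begin{Lemma}\label{good}
$(1)$ If $i$ is good, then $d(x,Z_{i-1}o)\le L\,d(x,Z_ny)$.

$(2)$ Given all variables except $s_i$, the index $i$ is bad with probability at most $2e^{-60}$.

$(3)$ Among any $k$ prescribed indices, at least $k/10$ are bad with probability at most $e^{-k}$.
\end{Lemma}

\begin{proof}
If $i$ is good, \eqref{eq:quad} with $x'=Z_ny$ gives $2d(x,p)\le2L\,d(x,Z_ny)$. This is (1).

Put $x_i=Z_{i-1}^{-1}x$ and $y_i=w_ig_{i+1}\cdots g_ny$. The two conditions read $d(x_i,s_io)\ge|x_i|+1$ and $d(y_i,s_i^{-1}o)\ge|y_i|+1$. So (2) follows from Corollary~\ref{sigma} and the symmetry of $\sigma$.

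The point $x_i$ depends only on the variables before $s_i$. Exposing the variables from left to right, we see that the first condition fails at $j$ prescribed indices with probability at most $e^{-60j}$. Exposing them from right to left gives the same bound for the second condition. In (3), one of the two conditions fails at $k/20$ or more indices. The probability of this is at most $2\cdot2^ke^{-3k}\le e^{-k}$.
\end{proof}

\begin{Lemma}\label{exit}
There are absolute constants $C,c>0$ such that
\[
Q_n(r)\le C\exp\big(-cn/t(2L^2r)\big)\qquad(n\ge1,\ r>0).
\]
\end{Lemma}

\begin{proof}
We may assume that $j=t(2L^2r)$ is finite. Condition on the event that $|Z_{i-1}|>2L^2r$ holds for the first time at a given $i\le j$. Apply Lemma~\ref{good} (1) and (2), with $x=y=o$, to the walk of length $j$. Summing over $i$, we find $\PP(|Z_j|>2Lr)\ge2/5$.

Now fix $x,y$, put $k=\lfloor n/j\rfloor$, and consider the indices $1,j+1,\dots,(k-1)j+1$. Suppose that $d(x,Z_ny)\le r$ and that fewer than $k/10$ of these indices are bad. Then fewer than $k/5$ of the distances $d(Z_{(i-1)j}o,Z_{ij}o)$, $1\le i<k$, exceed $2Lr$. These distances are independent, and each exceeds $2Lr$ with probability at least $2/5$. Hoeffding's inequality and Lemma~\ref{good} (3) finish the proof.
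\end{proof}

Let $g,h,h'$ be independent random elements of $\Gamma$, with $h$ and $h'$ equally distributed. For a convex Borel set $K$, the Schwarz inequality gives
\begin{equation}\label{eq:CS}
\PP(ghy\in K)^2\le\PP(ghy\in K,\ gh'y\in K)\le\PP\big(g\,\midp(hy,h'y)\in K\big).
\end{equation}
We will iterate this with the help of the following fact, which is immediate by induction for $0\le\varepsilon\le1$:
\begin{equation}\label{eq:rec}
\text{if }q_0=0\text{ and }q_i^2\le\varepsilon+q_{i-1}\ (1\le i\le l),\text{ then }q_l\le2\varepsilon^{2^{-l}}.
\end{equation}

\begin{Proposition}\label{doubling}
There is $A\ge1$, depending only on $L$, such that $t(2r)\le2^At(r)$ for all $r>0$.
\end{Proposition}

\begin{proof}
Apply \eqref{eq:CS} to a closed ball of radius $R'$, with $g$ a product of $n$ increments and $h,h'$ products of $n'$ increments. The event $d(hy,h'y)\le r$ has probability at most $Q_{n'}(r)$. Outside it, if $ghy$ and $gh'y$ lie in the ball, \eqref{eq:mid} puts their midpoint in a smaller concentric ball. Thus
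\[
Q_{n+n'}(R')^2\le Q_{n'}(r)+Q_n\big(\sqrt{R'^2-r^2/4}\,\big),
\]
where the last term is $0$ if $R'<r/2$. With $l=\lfloor64L^4\rfloor+1$, \eqref{eq:rec} gives $Q_{ln'}(4L^2r)\le2Q_{n'}(r)^{2^{-l}}$. If $t(2L^2r)$ is finite, Lemma~\ref{exit} shows that this is at most $1/2$ for $n'=C_L\,t(2L^2r)$, where the integer $C_L$ depends only on $L$. Hence $t(4L^2r)\le lC_L\,t(2L^2r)+1$ for all $r$, and the assertion follows.
\end{proof}

The next estimate says that a stretch of bounded increments protects the distance from $x$, whatever the continuation $y$ may be. Put $\vartheta=\sqrt{1-1/(4L^2)}$.

\begin{Proposition}\label{protect}
Suppose that $|g_i|\le T$ almost surely. For all $l,N\ge1$ and $x,y\in Y$,
\[
\PP\Big(d(x,Z_{lN}y)<|x|-\vartheta^l|y|-\frac{4NT}{1-\vartheta}\Big)\le2\exp(-2^{-l}N).
\]
\end{Proposition}

\begin{proof}
Let $h,h'$ be independent copies of $Z_N$, and let $z\in Y$. Condition on $h'$, and apply Lemma~\ref{good} to the walk that defines $h$, with the pair of points $(h'z,z)$. With probability at least $1-e^{-N}$ there is a good index, and then $d(hz,h'z)\ge v/L$, where $v=\max\{|z|-2NT,0\}$. In that case \eqref{eq:mid} and $\vartheta\ge\sqrt3/2$ give
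\[
|\midp(hz,h'z)|^2\le(v+3NT)^2-\frac{v^2}{4L^2}\le\Big(\vartheta v+\frac{3NT}{\vartheta}\Big)^2\le(\vartheta|z|+4NT)^2.
\]
Put $r_i=\vartheta^{l-i}|y|+4NT/(1-\vartheta)$, so that $r_{i-1}=\vartheta r_i+4NT$. Let
\[
K=\{p\mid d(x,p)<|x|-r_0\},\qquad q_i=\sup_{|z|\le r_i}\PP(Z_{iN}z\in K).
\]
Then $q_0=0$, and \eqref{eq:CS} gives $q_i^2\le e^{-N}+q_{i-1}$. Since $|y|\le r_l$, the assertion follows from \eqref{eq:rec}.
\end{proof}

\section{Proof of Theorem~\ref{A}}\label{sec:A}

By Lemma~\ref{change} below, it suffices to treat $\mu=\sigma*\tau$, where $\tau$ has full support and, in case (ii), finite logarithmic moment. Enlarge $A$ in Proposition~\ref{doubling} so that $\vartheta^A\le1/2$, and put $\beta=1/(40A^3)$. This number depends only on $L$. Throughout, $n$ is large, and all $o(\cdot)$ terms are deterministic and uniform in the points of $Y$ involved.

If $t(2L^2n)\le n^{1-2\beta}$, then Lemma~\ref{exit} gives $Q_n(n)\le\exp(-n^\beta)$, which is more than we need. So assume that $t(2L^2n)>n^{1-2\beta}$. Proposition~\ref{doubling} then gives $c>0$, depending only on $L$, with
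\begin{equation}\label{eq:t}
t(n^{1-u})\ge c\,n^{1-2\beta-Au}\qquad(u\ge0).
\end{equation}

\subsection{Choice of scales}
Put
\begin{gather*}
T=n^{1-1/(2A)},\qquad b=n^{1-2\beta},\qquad B=b\log^2n,\\
N=\lfloor n^{1/(4A)}\rfloor,\qquad m=\lfloor n^{1-5A\beta}\rfloor,
\end{gather*}
and let $l$ be the least integer with $\eta:=\vartheta^l\le n^{-6A\beta}$. Since $l=O(\log n)$, $2^{-l}\ge\eta^A$ and $5A\beta\le1/(8A)$, we have
\begin{equation}\label{eq:scales}
lN\le n^{1/3},\qquad2^{-l}N\ge n^{2\beta},\qquad lNT+\eta n+n^{2/3}=o(m).
\end{equation}
By \eqref{eq:t}, $t(T)>n^{1/3}+2$ and $t(b)>m+1$. If the walk stays within distance $r\ge L$ of $o$ up to time $j$, then $|w_i|\le3r$ for all $i\le j$. We conclude that
\begin{equation}\label{eq:tails}
\tau(|w|\le3T)^{\lceil n^{1/3}\rceil}\ge\tfrac12,\qquad\PP\big(\max_{i\le m}|Z_i|\le b\big)\ge\tfrac12 .
\end{equation}
In particular, $\tau(|w|>3T)\le n^{-1/3}$.

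\subsection{The gain in one round}
Put $m'=m-lN$. We claim that there is $\kappa\in(0,1]$, independent of $n$, such that
\begin{equation}\label{eq:round}
\E\min\big\{B,\ (d(x,Z_{m'}o)-|x|)^+\big\}\ge\kappa m/3\qquad\text{for all }x\in Y.
\end{equation}

Let $\PP'$ and $\E'$ refer to conditioning on the event that $|w_i|\le3b$ for all $i\le m'$. This event contains $\{\max_{i\le m'}|Z_i|\le b\}$, so it has probability at least $1/2$. Under $\PP'$ the increments are independent with law $\sigma*\tau'$, where $\tau'$ is $\tau$ conditioned on $|w|\le3b$. For large $n$ these laws satisfy the hypotheses of Proposition~\ref{mean}, with a fixed $\alpha$ and with $W=L+|w|$, where $w$ has law $\tau$. Moreover $\E'|g_1|\le L+3T+6bn^{-1/3}=o(m)$. Therefore
\[
\E'\big(d(x,Z_{m'}o)-|x|\big)\ge\kappa m-o(m).
\]

To truncate at $B$ we use the standard stopping argument of Hoffmann-J{\o}rgensen. Under $\PP'$ the increments have size at most $4b$, and the walk moves farther than $b$ within time $m'$ with probability at most $1/2$. Restarting the walk each time it has moved farther than $b$ gives $\PP'(|Z_{m'}|>5jb)\le2^{-j}$ for $j\ge1$. As $|Z_{m'}|\le4bm$, it follows that $\E'(|Z_{m'}|-B)^+\le1$. The random variable in \eqref{eq:round} is nonnegative, and is at least $d(x,Z_{m'}o)-|x|-(|Z_{m'}|-B)^+$. So its expectation is at least $\frac12(\kappa m-o(m))$. This proves \eqref{eq:round}.

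\subsection{Adding up the gains}
Put $k=\lfloor n/m\rfloor$. Since $Q_n\le Q_{km}$, it suffices to bound $Q_{km}(\kappa n/200)$. Fix $x,y\in Y$, and set
\[
D_i=d(x,Z_{im}o)\quad(0\le i<k),\qquad D_k=d(x,Z_{km}y).
\]
For $0\le i<k$, {\it round} $i$ consists of the increments $g_{im+1},\dots,g_{(i+1)m}$. Call it {\it open} if its first $lN$ increments have $|w|\le3T$. By \eqref{eq:scales} and \eqref{eq:tails}, each round is open with probability at least $1/2$.

Let $i<i'\le k$. Condition on round $i$ being open, and on all increments other than the first $lN$ of that round. Those $lN$ increments are then of the type considered in Proposition~\ref{protect}, with bound $4T$. If $u$ is their product, then $D_i=|x'|$ and $D_{i'}=d(x',uy')$, where $x'$ and $y'$ are fixed by the conditioning. Also $|y'|\le D_i+D_{i'}+4lNT$. Hence, outside an event $\mathcal E$ of probability at most $2k^2\exp(-n^{2\beta})$, we have
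\begin{equation}\label{eq:mono}
D_{i'}\ge D_i-\eta(D_i+D_{i'})-o(m)\qquad\text{for all open $i$ and all }i'>i.
\end{equation}

For even $i\le k-2$, put $X_i=\min\{B,(D_{i+1}-D_i)^+\}$ if rounds $i$ and $i+1$ are both open. In all other cases put $X_i=0$.

Suppose that $D_k\le n$ and that $\mathcal E$ does not occur. Taking $i'=k$ in \eqref{eq:mono} gives $D_i\le2n$ for every open $i$. Now let $i$ be open, and let $i'$ be the next open round, or $k$ if there is none. By \eqref{eq:mono} and $\eta n=o(m)$, we have $D_{i'}-D_i\ge-o(m)$. If $X_i>0$, then $i'=i+1$ and $D_{i'}-D_i\ge X_i$. Summing over the open rounds, we obtain
\begin{equation}\label{eq:sum}
D_k\ge\sum_iX_i-o(n).
\end{equation}

For even $i\le k-2$, the variable $X_i$ is determined by the rounds up to $i+1$. If round $i$ is open, its first $lN$ increments change the distance from $x$ by at most $4lNT$, and \eqref{eq:round} applies to the remaining $m'$. Round $i+1$ is independent of all this. So the conditional expectation of $X_i$, given the rounds before $i$, is at least
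\[
\tfrac14(\kappa m/3-4lNT)\ge\kappa m/15.
\]
Using $e^{-u}\le1-u/2$ on $[0,1]$ and $\lfloor k/2\rfloor m\ge n/3$, we get $\E\exp(-\sum_iX_i/B)\le\exp(-\kappa n/(90B))$. Hence
\[
\PP\Big(\sum_iX_i\le\frac{\kappa n}{100}\Big)\le\exp\Big(-\frac{\kappa n}{900B}\Big).
\]
Together with \eqref{eq:sum}, this yields
\[
Q_n\Big(\frac{\kappa n}{200}\Big)\le2k^2\exp(-n^{2\beta})+\exp\Big(-\frac{\kappa n^{2\beta}}{900\log^2n}\Big)\le\exp(-n^\beta).
\]
This proves \eqref{eq:main}. The last assertion of Theorem~\ref{A} follows from the Borel--Cantelli lemma. \qed

\section{Proof of Theorem~\ref{B}}\label{sec:B}

Let $\Gamma$ be the free product of groups $\langle w_k\rangle$, $k\ge1$, of order two, with word length $\|\cdot\|$. Put $\Gamma_k=\langle w_1,\dots,w_k\rangle$ and $\Gamma_0=\{e\}$. An element of $\Gamma_k$ is a product of syllables from $\Gamma_{k-1}$ separated by letters $w_k$. We build a space in which all syllables of length at most $r_k$ can be traversed simultaneously, in orthogonal directions. The price is a displacement $|w_k|$ exponential in $r_k$, which accounts for the logarithm.

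\subsection{Construction of a cube complex}
Let $P$ be the set of oriented edges of the Cayley tree of $\Gamma$. The {\it $k$-edge} $p=(t,k)$ goes from $t$ to $tw_k$, and $\bar p$ denotes its reverse. The group $\Gamma$ acts freely on $P$. The set $P_k=\Gamma_k\times\{1,\dots,k\}$ is the disjoint union of its $k$-edges and of the sets $tP_{k-1}$, one for each coset $t\Gamma_{k-1}\subset\Gamma_k$. These cosets and $k$-edges form a tree $\mathcal T_k$, which we root at $\Gamma_{k-1}$.

We define inductively $I_k\subset P_k$ and a family $\Omega_k$ of subsets of $P_k$, starting from $I_0=\emptyset$ and $\Omega_0=\{\emptyset\}$. At stage $k$, first choose a finite union $K_k\supset I_{k-1}$ of $\Gamma_{k-1}$-translates of $I_{k-1}$, with
\begin{equation}\label{eq:K}
\#(K_k\setminus I_{k-1})\ge k\qquad\text{if }k\ge3.
\end{equation}
We check below that this is possible. Then choose an integer $r_k\ge1$, to be specified in \S\ref{sec:walks}, and put
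\[
J_k=\bigcup\{vK_k\mid v\in\Gamma_{k-1},\ \|v\|\le r_k\}.
\]
Let $I_k$ be the union of $I_{k-1}$, the set of $k$-edges of $\mathcal T_k$ pointing toward the root, and the sets $aJ_k$, where $a$ runs over the shortest elements of the cosets other than the root. Let $\Omega_k$ consist of those $X\subset P_k$ with $X\sd I_k$ finite such that, for every $t\in\Gamma_k$ and $p=(t,k)$:
\begin{enumerate}
\item[(C0)] $t^{-1}X\cap P_{k-1}\in\Omega_{k-1}$;
\item[(C1)] $p\in X$ or $\bar p\in X$;
\item[(C2)] if $p\in X$, then $X$ contains $tK_k$ and every $k$-edge other than $\bar p$ that ends in $t\Gamma_{k-1}$;
\item[(C3)] if $\bar p\notin X$, then $X\cap tP_{k-1}=tJ_k$.
\end{enumerate}
Unfolding (C0), these conditions form a list of clauses of the forms ``$p\in X$ or $q\in X$'' and ``$p\in X$ implies $q\in X$''. Therefore $\Omega_k$ is closed under finite unions and under the majority operation on three sets. One checks directly that $I_k\in\Omega_k$. The set $I_k\setminus P_{k-1}$ is $\Gamma_{k-1}$-invariant, and
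\begin{equation}\label{eq:wk}
w_kI_k\sd I_k=\{(e,k),(w_k,k)\}\cup(J_k\setminus I_{k-1})\cup w_k(J_k\setminus I_{k-1}).
\end{equation}
Hence $gI_k\sd I_k$ is finite for $g\in\Gamma_k$, and $\Gamma_k$ preserves $\Omega_k$. The $k$-edges of $I_k$ determine the root, so by induction $I_k$ has trivial stabilizer. The map $g\mapsto\#(gI_k\setminus I_k)-\#(I_k\setminus gI_k)$ is a homomorphism to $\mathbb Z$. As $\Gamma_k$ is generated by involutions, we get
\begin{equation}\label{eq:index}
\#(gI_k\setminus I_k)=\#(I_k\setminus gI_k).
\end{equation}

\begin{Lemma}\label{finite}
For each $M$, only finitely many $X\in\Omega_k$ satisfy $\#(X\sd I_k)\le M$. If $k>\max\{M,2\}$, all of them satisfy $X\sd I_k\subset P_{k-1}$.
\end{Lemma}

\begin{proof}
We use induction on $k$. The assertion for $k-1$, the triviality of the stabilizer and \eqref{eq:index} show that $\#(vI_{k-1}\setminus I_{k-1})$ is bounded only on finite sets of $v\in\Gamma_{k-1}$. In particular \eqref{eq:K} can be achieved, since $\Gamma_{k-1}$ is infinite for $k\ge3$.

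Say that $X$ {\it reaches} a coset if it is the root, or if the $k$-edge entering it from the side of the root belongs to $X$. By (C2), the reached cosets form a subtree of $\mathcal T_k$, and it has at most $M+1$ vertices. By (C1) and (C3), $X$ differs from $I_k$ only on the edges of this subtree and on the sets $tP_{k-1}$ belonging to its vertices.

Suppose that a reached coset with shortest element $a$ has a reached child through the edge $(av,k)$. Then $X\supset avK_k$, so $\#(vI_{k-1}\setminus J_k)\le M$. This leaves finitely many $v$, hence finitely many subtrees. For each of them, (C0) and the induction hypothesis leave finitely many $X$.

If $X\sd I_k\not\subset P_{k-1}$, then a child of the root is reached, and $X\supset vK_k$ for some $v\in\Gamma_{k-1}$. For $k\ge3$, \eqref{eq:index} and \eqref{eq:K} then give $M\ge\#(vK_k\setminus I_{k-1})\ge\#(K_k\setminus I_{k-1})\ge k$.
\end{proof}

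Put $I=\bigcup_kI_k$, and identify $X\in\Omega_k$ with $X\cup(I\setminus P_k)$. This identification is $\Gamma_k$-equivariant, and it identifies $\Omega_{k-1}$ with $\{X\in\Omega_k\mid X\sd I_k\subset P_{k-1}\}$. So $\Omega=\bigcup_k\Omega_k$ is a $\Gamma$-invariant family of subsets of $P$, closed under finite unions and majority. By Lemma~\ref{finite}, for each $M$ it has only finitely many members with $\#(X\sd I)\le M$.

Join two members of $\Omega$ if they differ in one element, and let $\Omega^0$ be the component of $I$. Define $\Omega_k^0\subset\Omega_k$ in the same way. Taking the union with a fixed member, or the majority with two fixed members, maps paths to paths. Hence these components are closed under both operations. Moreover, the majority with $X$ and $X'$ maps any path from $X$ to $X'$ to one that changes only elements of $X\sd X'$. By induction, the graph distance between $X$ and $X'$ is $\#(X\sd X')$.

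Thus $\Omega^0$ is a locally finite median graph. Let $Y\subset[0,1]^P$ be the union of the finite-dimensional faces all of whose vertices lie in $\Omega^0$, with the piecewise Euclidean length metric. The cube complex of a median graph is $\cat$, by \cite[Theorem 6.1]{Che} and Gromov's criterion; see \cite[Appendix B]{Le} for unbounded dimension. We take $o=I$.

\subsection{An upper bound for the displacement}
Write $g\in\Gamma_k$ in reduced form as $v_0w_kv_1\cdots w_kv_l$ with $v_j\in\Gamma_{k-1}$, and put $V(g)=\sum_j\|v_j\|^2$. Let $\Lambda_k\ge1$ be an upper bound for $\#(w_iK_k\sd K_k)$, $i<k$, chosen before $r_k$. We write $C_k$ for constants that depend on the first $k$ stages, including $r_k$.

\begin{Lemma}\label{short}
The group $\Gamma_k$ preserves $\Omega_k^0$, and for $g$ as above,
\[
|g|\le2l+\frac{2\Lambda_k}{r_k}V(g)+C_k\sqrt{1+l+V(g)}.
\]
\end{Lemma}

\begin{proof}
By induction, all finite unions of $\Gamma_{k-1}$-translates of $I_{k-1}$ lie in $\Omega_{k-1}^0$. This settles the case $l=0$, so let $l\ge1$. Put $a_0=e$, $b_j=a_jv_j$, $a_{j+1}=b_jw_k$, and $p_j=(b_{j-1},k)$ for $1\le j\le l$. Call $X\cap a_jP_{k-1}$ the $j$th {\it trace} of $X$.

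The sets $I_k$ and $gI_k$ differ only in their $l+1$ traces and in the edges $p_j,\bar p_j$. The first contains the $\bar p_j$ and has traces $I_{k-1},a_1J_k,\dots,a_lJ_k$. The second contains the $p_j$ and has traces $b_0J_k,\dots,b_{l-1}J_k,b_lI_{k-1}$.

Start from $I_k$. For $j=0,\dots,l-1$ in turn, add $b_jK_k$ to the $j$th trace, following a shortest path in $a_j\Omega_{k-1}^0$, and then add $p_{j+1}$. At step $j$, all $k$-edges ending in $a_j\Gamma_{k-1}$ are already present. So (C3) imposes nothing on the $j$th trace, and (C2) permits adding $p_{j+1}$. We thus obtain an edge path in $\Omega_k$ from $I_k$ to a set $X$ containing all $p_j$ and $\bar p_j$.

Enlarging the $0$th trace takes at most $C_k(1+\|v_0\|)$ edges. For $0<j<l$ it takes $\#(v_jK_k\setminus J_k)$ edges. This number is zero if $\|v_j\|\le r_k$, and otherwise it is at most $\Lambda_k\|v_j\|\le\Lambda_k\|v_j\|^2/r_k$. So the path has length at most
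\[
l+\Lambda_kV(g)/r_k+C_k(1+\|v_0\|).
\]
In the same way we go from $gI_k$ to a set $X'$ containing all $p_j$ and $\bar p_j$, with $v_l$ in place of $v_0$ in the bound.

Now $X$ and $X'$ differ only in their traces, the $j$th ones in at most $C_k(1+\|v_j\|)$ elements. Both $j$th traces contain $a_jK_k$ if $j>0$, and $b_jK_k$ if $j<l$. So does every set on a shortest path between them. These inclusions are all that (C1)--(C3) require of the traces. Hence the $l+1$ shortest paths can be followed independently, and their product is a Euclidean box made of cubes of $Y$. Its diagonal joins $X$ to $X'$ and has length at most $C_k\sqrt{1+l+V(g)}$.
\end{proof}

\begin{Lemma}
The space $Y$ is proper, and $\Gamma$ acts on it properly, with no fixed point in $\partial Y$ and no invariant flat subspace.
\end{Lemma}

\begin{proof}
By Lemma~\ref{short}, $\Gamma$ acts on $Y$. The inclusion $Y\subset\mathbf 1_I+\ell^2(P)$ is equivariant and $1$-Lipschitz. If $\|y-\mathbf 1_I\|_2\le M$, then a nearest vertex $X$ of the smallest cube containing $y$ has $\#(X\sd I)\le4M^2$. So a subset of $Y$ that is bounded in $\ell^2$ lies in finitely many cubes. Thus $Y$ is proper, and so is the action, since $I$ has trivial stabilizer. The group $\Gamma_3$ contains a nonabelian free group. By Bieberbach's theorem it cannot act properly on a Euclidean space, so there is no invariant flat subspace.

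Since $\Gamma_3$ is nonamenable and acts freely on $P$, there is $C$ with $\|f\|_2\le C\max_{i\le3}\|w_if-f\|_2$ for all $f\in\ell^2(P)$. Along a ray to a fixed point of $\partial Y$, the displacements of $w_1,w_2,w_3$ would be bounded. The ray would then be bounded in $\ell^2$, hence in $Y$, which is absurd.
\end{proof}

\subsection{Choice of the measures}\label{sec:walks}

\begin{Lemma}\label{slow}
Let $k\ge3$, and let $\nu$ be a probability measure on $\{e,w_1,\dots,w_k\}$ with $\nu(w_k)=\varepsilon>0$ and $\nu(w_1),\nu(w_2)\ge\varepsilon$. Then the $\nu$-walk satisfies
\[
\E|Z_n|\le\Big(2\varepsilon+\frac{24\Lambda_k}{\varepsilon r_k}\Big)(n+1)+C_k\sqrt{(n+1)/\varepsilon}.
\]
\end{Lemma}

\begin{proof}
Identify $\Gamma_k/\Gamma_{k-1}$ with the set of reduced words that are empty or end in $w_k$. Draw an arrow from $u$ to $w_iu$, for $i\in\{1,2,k\}$, whenever $w_iu$ is a longer word of this kind. The empty word has one outgoing arrow and no incoming one. Every other word has at least two outgoing arrows and at most one incoming one. Let $\mathcal P$ be the self-adjoint Markov operator of $\nu$ on $\ell^2(\Gamma_k/\Gamma_{k-1})$. Summing $(s-t)^2\ge s^2/4-t^2/3$ over the arrows gives
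\[
\langle f,(1-\mathcal P)f\rangle\ge\varepsilon\sum_{u\to u'}(f(u)-f(u'))^2\ge\frac\varepsilon6\|f\|_2^2.
\]
Hence $\sum_{i\ge0}\nu^i(\Gamma_{k-1})\le6/\varepsilon$.

The walk visits every vertex between $e$ and $Z_n$ in the Cayley tree. So $V(Z_n)$ is at most the number of pairs $0\le i,i'\le n$ with $Z_i^{-1}Z_{i'}\in\Gamma_{k-1}$, and $\E V(Z_n)\le12(n+1)/\varepsilon$. The expected number of letters $w_k$ in $Z_n$ is at most $\varepsilon n$. Now apply Lemma~\ref{short}.
\end{proof}

At stage $k$, once $K_k$ and $\Lambda_k$ are fixed, we choose $\varepsilon_k\in(0,1)$ and put
\[
r_k=\lceil24\cdot4^k\Lambda_k/\varepsilon_k\rceil .
\]
By \eqref{eq:wk}, $|w_k|\le2+2\#(K_k\setminus I_{k-1})+2\Lambda_kr_kk^{r_k}$. Thus $\log(1+|w_k|)\le\Lambda_k'/\varepsilon_k$, where $\Lambda_k'$ does not depend on $\varepsilon_k$. Since $\phi(t)=o(\log t)$, we can take $\varepsilon_k$ so small that
\[
\varepsilon_k\phi(e^{\Lambda_k'/\varepsilon_k})\le2^{-k},\qquad\varepsilon_k\Lambda_k'\le2^{-k},\qquad\varepsilon_k\le\min\{\varepsilon_{k-1},\,4^{-k}/n_{k-1}\}.
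\]
Here $\varepsilon_0=n_0=n_1=n_2=1$. For $k\ge3$ we then choose $n_k>n_{k-1}$ so large that the bound in Lemma~\ref{slow}, with $\varepsilon=\varepsilon_k$ and $n=n_k$, is at most $4^{1-k}n_k$. This is possible because the coefficient of $n+1$ there is at most $3\cdot4^{-k}$.

\medskip\noindent{\it Proof of Theorem~\ref{B}.}
(1) Put $\mu(w_k)=\varepsilon_k$, and give the remaining mass to $e$. This measure is symmetric and nondegenerate, and $\int\phi(|g|)\,d\mu<\infty$. Up to time $n_k$, a letter $w_j$ with $j>k$ occurs with probability at most $4^{-k}$. Replacing such letters by $e$ gives a walk as in Lemma~\ref{slow}. By Markov's inequality,
\[
\PP(|Z_{n_k}|>2^{-k}n_k)\le4^{-k}+2^{2-k}\qquad(k\ge3),
\]
and the Borel--Cantelli lemma proves (1).

(2) Put $\mu'(w_k)=\varepsilon_k^2$, and give the remaining mass to $e$. Its logarithmic moment is at most $\sum_k\varepsilon_k\Lambda_k'<\infty$. Let $\nu_k$ give mass $\varepsilon_j^2$ to $w_j$ for $j<k$, mass $\varepsilon_k$ to $w_k$, and the rest to $e$. For large $k$, Lemma~\ref{slow} shows that its rate of escape is at most $3\cdot4^{-k}<\kappa$. Its entropy relative to $\mu'$ is
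\[
H_k=\varepsilon_k\log\frac1{\varepsilon_k}+\nu_k(e)\log\frac{\nu_k(e)}{\mu'(e)},
\]
which tends to $0$. Fix a large $k$ and $\delta>0$. With probability tending to $1$, a sequence of $n$ increments with law $\nu_k$ satisfies both $|Z_n|\le\kappa n$ and $\prod_i\mu'(g_i)\ge e^{-n(H_k+\delta)}\prod_i\nu_k(g_i)$. Summing over these sequences, we find that the $\mu'$-walk satisfies
\[
\liminf_n\tfrac1n\log\PP(|Z_n|\le\kappa n)\ge-H_k-\delta .
\]
Letting $\delta\to0$ and $k\to\infty$ proves (2). \qed

\section{Replacing $\mu$ by $\sigma*\tau$}\label{sec:change}

We return to the setting of \S\ref{sec:mean}, and write $Q_n^\nu(r)$ for the concentration function of the $\nu$-walk. The following lemma shows that \eqref{eq:main} for $\sigma*\tau$ implies \eqref{eq:main} for $\mu$, with a smaller $\kappa$ and with $\beta/2$ in place of $\beta$.

\begin{Lemma}\label{change}
For every nondegenerate $\mu$ there are $a,c>0$ and a probability measure $\tau$ with full support such that
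\[
Q_n^\mu(r)\le4ne^{-cn}+4n^2Q_{\lfloor an\rfloor}^{\sigma*\tau}(r)\qquad(n\ge1,\ r>0).
\]
If $\mu$ has finite logarithmic moment, so does $\tau$.
\end{Lemma}

\begin{proof}
The measure $\nu=\sum_{i\ge0}2^{-i-1}\mu^i$ has full support, and
\[
\nu^n\ge4^{-n}\binom{2n-1}{n}\mu^n\ge\frac{\mu^n}{4n}.
\]
Thus $Q_n^\mu\le4nQ_n^\nu$. Write $\nu=\alpha\sigma+(1-\alpha)\lambda$, where $\alpha\in(0,1)$ and $\lambda$ is a probability measure with full support. Put $\tau=\sum_{i\ge0}\alpha(1-\alpha)^i\lambda^i$. The assertion on moments follows from the subadditivity of $\log(1+|g|)$.

Sample the $\nu$-walk by marking each time independently with probability $\alpha$, and using $\sigma$ at marked times and $\lambda$ at the others. Let $t_1<t_2<\cdots$ be the marked times, and put $j=\lfloor\alpha n/2\rfloor$. Then $\PP(t_{j+1}>n)\le e^{-cn}$ for some $c>0$. The product $G=g_{t_1}\cdots g_{t_{j+1}-1}$ has law $(\sigma*\tau)^j$. Let $U_i$ be the product of the $i$ increments starting at time $t_{j+1}$. For each $i$, $G$ is independent of $(Z_{t_1-1},U_i)$. If $t_{j+1}\le n$, then $Z_n=Z_{t_1-1}GU_i$ for some $1\le i\le n$. Therefore $Q_n^\nu(r)\le e^{-cn}+nQ_j^{\sigma*\tau}(r)$, and the lemma holds with $a=\alpha/2$.
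\end{proof}

\end{document}
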